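\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\J}{\mathcal J}
\newcommand{\Dirac}{\slashed{\partial}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\dett}{{\det}_3}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Chiral symmetry breaking and mass generation\\ in the continuum Yukawa model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Yukawa model with $N\ge2$ flavours of massless Dirac fermions breaks its chiral symmetry for every coupling constant and every boson mass. We also prove that its flavour-changing scalar densities have exponentially decaying correlations. Both results concern the continuum theory, with no ultraviolet cutoff, in the infinite volume limit. The proof uses the Coleman correspondence at the free fermion point to turn the model into a periodic perturbation of the free field at the marginal value $\beta=8\pi$. A monotone renormalization group then carries any such perturbation to strong coupling.
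\end{abstract}

\section{Introduction and main results}

Fermions can become massive even when a chiral symmetry of the action forbids a mass term, because the symmetry can break spontaneously. Following Gross and Neveu \cite{GN}, this is expected in two dimensions for an arbitrarily weak attraction between $N\ge2$ flavours. The predicted mass is exponentially small in the inverse coupling, so no expansion around the massless theory detects it. The proofs in the literature take $N$ large and keep an ultraviolet cutoff \cite{KMR,FG}. Here we treat every $N\ge2$ and every coupling in a theory without cutoff: the Yukawa model, in which a scalar field carries the attraction.

\subsection{The massless Yukawa model}

The model with parameters $\lambda>0$ and $r\in\R$ has the formal density
\begin{equation}\label{e:formal}
\exp\Big[-\int_{\R^2}dx\,\Big(\sum_{l=1}^N\bar\psi^l(\Dirac+\sigma)\psi^l+\frac{|\nabla\sigma|^2}{2\lambda^2}+r\sigma^2\Big)\Big],
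\qquad
\Dirac=\begin{pmatrix}0&2\bar\partial\\2\partial&0\end{pmatrix}.
\end{equation}
Thus $\lambda$ is the Yukawa coupling and $2r\lambda^2$ is the squared boson mass. The chiral symmetry is $(\sigma,\psi,\bar\psi)\mapsto(-\sigma,\gamma_5\psi,-\bar\psi\gamma_5)$.

We integrate out the fermions as in \cite{Seiler}. Identify $\R^2$ with $\mathbb C$ and let
\[
S_0(x,y)=\frac1{2\pi}\begin{pmatrix}0&1/(\bar x-\bar y)\\1/(x-y)&0\end{pmatrix}.
\]
For a compactly supported mass matrix $\zeta=\mathrm{diag}(\zeta_+,\zeta_-)$, the renormalized determinant is $D(\zeta)=e^{Q(\zeta)}\dett(1+S_0\zeta)$. Here $\dett$ is the regularized determinant \cite{Simon}, and
\begin{equation}\label{e:Q}
Q(\zeta)=\lim_{\epsilon\to0}\Big[\int_{|x-y|>\epsilon}dx\,dy\,\frac{\zeta_+(x)\zeta_-(y)}{4\pi^2|x-y|^2}-\frac{\log\epsilon^{-1}}{2\pi}\int dx\,\zeta_+\zeta_-\Big]
\end{equation}
is the finite part of $-\frac12\Tr(S_0\zeta)^2$. The subtraction is the usual boson mass counterterm. For a disc $\Lambda$, let $\nu^{\rm GFF}_\Lambda$ be the Gaussian measure with covariance $\lambda^2(-\Delta_\Lambda)^{-1}$ and Dirichlet boundary conditions. The finite volume Yukawa measure is
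\begin{equation}\label{e:nu}
\nu_\Lambda(d\sigma)\propto\exp\Big[N\wick{Q(\sigma)}-r\int dx\,\wick{\sigma^2}\Big]\dett(1+S_0\sigma)^N\,\nu^{\rm GFF}_\Lambda(d\sigma),
\end{equation}
with expectation $\avg{\cdot}_\Lambda$. Our first result is that the chiral symmetry is always broken. We write $f_x=f(\cdot-x)$.

\begin{theorem}\label{thm:ssb}
Let $N\ge2$, $\lambda>0$ and $r\in\R$. Then \eqref{e:nu} defines a probability measure. As $\Lambda\uparrow\R^2$, its moments converge to those of a measure $\nu$ on $\mathcal S'(\R^2)$ which is even, is Euclidean invariant, and has finite exponential moments. There is $0\le f\in C_c^\infty(\R^2)$ such that
\begin{equation}\label{e:lro}
\inf_{x\in\R^2}\avg{\sigma(f)\sigma(f_x)}_\nu>0.
\end{equation}
\end{theorem}

By the mean ergodic theorem, the spatial average $\mathfrak m$ of $\sigma$ exists in $L^2(\nu)$, and \eqref{e:lro} gives $\avg{\mathfrak m^2}_\nu>0$. Conditioning on $\pm\mathfrak m>0$ therefore produces two Euclidean invariant phases. They are exchanged by the chiral symmetry and have $\avg\sigma\ne0$.

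Our second result concerns the fermions. Given $\sigma$, they are free with propagator $S_\sigma=(1+S_0\sigma)^{-1}S_0$. For test functions with disjoint supports, the two-point function of the flavour-changing scalar density is thus defined by
\begin{equation}\label{e:meson}
\avg{\bar\psi^1\psi^2(f)\,\bar\psi^2\psi^1(f')}_\Lambda=-\avg{\Tr(S_\sigma fS_\sigma f')}_\Lambda .
\end{equation}
For free massless fermions its kernel is $1/(2\pi^2|x-y|^2)$.

\begin{theorem}\label{thm:mass}
Let $N\ge2$, $\lambda>0$ and $r\in\R$. There are $m>0$ and $C<\infty$ such that, for all nonnegative $f,f'\in C_c^\infty(\R^2)$ with disjoint supports and all sufficiently large discs $\Lambda$ centred at the origin,
\[
0\le\avg{\bar\psi^1\psi^2(f)\,\bar\psi^2\psi^1(f')}_\Lambda\le C\int dx\,dy\,f(x)f'(y)\,\frac{e^{-m|x-y|}}{|x-y|^2}.
\]
\end{theorem}

Theorem~\ref{thm:mass} is the sense in which we prove mass generation. We do not prove a gap in the remaining channels, such as that of $\sigma$ or of a single fermion. We also do not obtain the size of $m$ at weak coupling.

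\subsection{Heuristics and previous results}

The Coleman correspondence \cite{Coleman} replaces $\bar\psi^l\psi^l$ by a multiple of $\wick{\cos\theta_l}$, where the $\theta_l$ are free fields with covariance $4\pi(-\Delta)^{-1}$. For large $r$, integrating out $\sigma$ leaves the Gross--Neveu interaction $(\sum_l\cos\theta_l)^2$ with a small coefficient; see \cite{Witten}. When $N\ge2$ this contains $\cos(\theta_1-\theta_2)$, a sine-Gordon term with $\beta=8\pi$. In the flow of \cite{Kosterlitz}, such a term first lowers the effective $\beta$ and then grows until it pins the field. For $N=1$ only $\beta=16\pi$ occurs, and a massless phase is expected at weak coupling. The same distinction was predicted for the Peierls instability with quantum phonons \cite{FH}.

The Yukawa model with a bare fermion mass is a classical subject. Its stability was proved in the Euclidean setting in \cite{Seiler,SS}, and its weakly coupled phase was constructed in \cite{MS,CR}. A low temperature expansion yields two phases in the pseudoscalar model \cite{BG}. Battle and Rosen \cite{BR} proved the FKG inequality by putting the boson on a lattice, and we use the same kind of approximation.

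The Gross--Neveu model with a bare mass was constructed in \cite{GK,FMRS}. Without bare mass, Kopper, Magnen and Rivasseau \cite{KMR} proved symmetry breaking and decay of the fermion propagator for large $N$ with a cutoff. Fabbri and Goller \cite{FG} proved long-range order for lattice versions, also for large $N$.

On the bosonic side, Lammers \cite{Lammers} proved a dichotomy for scalar height functions, and Bhattacharya \cite{Bh} recently gave a construction of the scalar sine-Gordon theory at $\beta=8\pi$ with a mass gap. Our bosonized model has several components and a nonlocal, singular interaction, so these results do not apply to it.

The input we take from bosonization is the theorem of Bauerschmidt and Webb \cite{BW} for coupling constants that are space-dependent and of arbitrary size. Our correlation inequalities go back to Ginibre \cite{Ginibre}, Fr\"ohlich and Park \cite{FP}, and Messager, Miracle-Sol\'e and Pfister \cite{MMP}. Inequality \eqref{e:rsd} below is due to Regev and Stephens-Davidowitz \cite{RSD} for lattice Gaussians. Gluing squares only through their side averages is an idea from nonconforming finite elements \cite{RT}.

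\subsection{Outline of the paper}

Section~\ref{sec:bos} bosonizes the determinant and derives the correlation inequalities. Section~\ref{sec:main} states an ultraviolet and an infrared estimate and deduces the main theorems. These estimates are proved in Sections~\ref{sec:uv} and~\ref{sec:ir}. The infrared estimate, Theorem~\ref{thm:ir}, is the main new ingredient, and it does not refer to fermions.

\subsection{Notation}

We fix $\delta=1/40$ and write $\|\cdot\|_{-\delta}$ for the norm of $C^{-\delta}=B^{-\delta}_{\infty,\infty}$. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_{S_p}$ for Schatten norms, and we set $\J=(1-\Delta)^{-1/2}$. A \emph{flat} variable is the limit of a centred Gaussian variable whose variance tends to infinity. On periodic functions it acts as the uniform distribution. The \emph{free field} of a space of functions is the standard Gaussian field for the energy
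\[
\|\theta\|_{\mathcal E}^2=\frac1{4\pi}\int dx\,|\nabla\theta|^2,
\]
with flat zero modes.

\section{Bosonization and correlation inequalities}\label{sec:bos}

\subsection{Fermionic side: the determinant}

\begin{lemma}\label{lem:schatten}
If $\tau$ is supported in a square $\Lambda$ with $|\Lambda|\ge1$, then $\|\J^{2/5}\tau\J^{2/5}\|_{S_p}\le C|\Lambda|^{1/p}\|\tau\|_{-\delta}$ for $3\le p\le\infty$.
\end{lemma}

\begin{proof}
Multiplication by $\tau$ maps $H^{2\delta}$ to $H^{-2\delta}$ with norm at most $C\|\tau\|_{-\delta}$, which gives the case $p=\infty$. Let $\chi$ be a smooth cutoff equal to $1$ near $\Lambda$, and let $\gamma=\frac25-2\delta>\frac13$. By the Kato--Seiler--Simon inequality \cite{Simon}, both $\chi\J^\gamma$ and $\J^{-1}\chi\J^{1+\gamma}$ have $S_6$ norm at most $C|\Lambda|^{1/6}$. By interpolation, so does $\J^{-2\delta}\chi\J^{2/5}$. Writing $\tau=\chi\tau\chi$ gives the case $p=3$, and the others follow.
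\end{proof}

Locally $S_0$ has order $-1$. Hence $\dett(1+S_0\zeta)$, computed on $H^{1/2}$, is an entire function of $\zeta\in C^{-\delta}$ supported in a fixed compact set, and it is bounded by $\exp(C\|\zeta\|_{-\delta}^3)$. This is its meaning in \eqref{e:nu}. Likewise, $-\Tr(S_\sigma fS_\sigma f')$ is the second derivative of $\log D$ in the directions $f,f'$. It is continuous in $\sigma\in C^{-\delta}$ wherever $\dett(1+S_0\sigma)\ne0$.

For real $\sigma$ and $k$, let $D(\sigma,k)$ denote $D(\zeta)$ with $\zeta_\pm=\sigma e^{\pm ik}$. A \emph{step function} is a finite linear combination of indicators of squares. The next lemma identifies \eqref{e:meson} as a vortex correlation.

\begin{lemma}\label{lem:vortex}
Let $\sigma$ be a real step function with $D(\sigma)\ne0$. Let $x\neq y$ and $\vartheta(w)=\arg\frac{w-y}{w-x}$. Then
\begin{equation}\label{e:vortex}
-\tr S_\sigma(x,y)S_\sigma(y,x)=\frac1{2\pi^2|x-y|^2}\,\frac{D(\sigma,2\vartheta)}{D(\sigma)}.
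\end{equation}
\end{lemma}

\begin{proof}
With $\varepsilon$ the antisymmetric unit matrix, $\varepsilon(\Dirac+\sigma)$ is an antisymmetric operator. Thus $S_\sigma(y,x)$ is the adjugate of $S_\sigma(x,y)$, and the left-hand side equals $-2\det S_\sigma(x,y)$.

Suppose first that $\sigma$ vanishes near $x$ and $y$. Put
\[
S_0'=S_0-S_0(\cdot,y)S_0(x,y)^{-1}S_0(x,\cdot),\qquad R(w)=\frac{w-y}{w-x}.
\]
The $21$-entry of $S_0'(w,w')$ is $R(w')/(2\pi R(w)(w-w'))$, the $12$-entry is its conjugate, and the diagonal entries vanish. Conjugation by $\mathrm{diag}(\bar R,R)$ therefore maps $S_0'\sigma$ to $S_0\zeta$ with $\zeta_\pm=\sigma e^{\pm2i\vartheta}$. Since $\zeta_+\zeta_-=\sigma^2$, we have $Q(\zeta)-Q(\sigma)=-\frac12\Tr[(S_0'\sigma)^2-(S_0\sigma)^2]$. The formula for a rank two perturbation of a determinant now gives
\[
\frac{D(\sigma,2\vartheta)}{D(\sigma)}
=\det\big[1-S_0(x,y)^{-1}S_0(x,\cdot)\sigma(1+S_0\sigma)^{-1}S_0(\cdot,y)\big]
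=\frac{\det S_\sigma(x,y)}{\det S_0(x,y)},
\]
which is \eqref{e:vortex}.

In general, remove small discs around $x$ and $y$ from the support of $\sigma$. As they shrink, $\sigma$ and $\sigma e^{2i\vartheta}$ converge in $H^{1/8}$ and in every $L^p$ with $p<\infty$, so the determinants converge. The propagator converges because $S_\sigma=S_0-S_0\sigma S_0+S_0\sigma(1+S_0\sigma)^{-1}S_0\sigma S_0$ and $S_0\sigma S_0(\cdot,y)$ is locally in $L^4$.
\end{proof}

\subsection{Bosonic side: a local form of the Coleman correspondence}

Call a function \emph{admissible} if it is bounded and belongs to $H^{1/8}$.

\begin{proposition}\label{prop:bos}
Let $K$ be a compact subset of an open disc $U$. There are continuous centred Gaussian fields $\Xi_\epsilon$ on $K$ and constants $b_\epsilon>0$, $c_\epsilon$ such that
\begin{equation}\label{e:z}
z(\sigma,k)=\lim_{\epsilon\to0}e^{-c_\epsilon\|\sigma\|^2}\,\E\exp\Big[b_\epsilon\int dx\,\sigma\cos(\Xi_\epsilon+k)\Big]
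\end{equation}
exists whenever $\sigma$ is supported in $K$ and $\sigma e^{ik}$ is admissible. The convergence is bounded uniformly in $k$ and in $|\sigma|$ from a bounded set of admissible functions.

Let $K_i\subset U_i$ be finitely many such pairs, with disjoint discs. Let $h$ be the harmonic extension into the $U_i$ of the free field on $\R^2$. Then, for $\sigma$ supported in $\bigcup_iK_i$,
\begin{equation}\label{e:bos}
D(\sigma,k)=\E\prod_iz_i(\sigma\1_{K_i},k+h).
\end{equation}
In particular $D(\sigma,k)\ge0$.
\end{proposition}

\begin{proof}
\emph{Splitting the field.} Choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1\in C_c^\infty(U)$ equals $1$ near $K$. Let $M^2\ge|\nabla\chi_1|^2+|\nabla\chi_2|^2$. If $f$ is supported near $K$ and $w=(-\Delta+M^2)^{-1}f$, then $\|\nabla(\chi_1w)\|^2\le\|\nabla w\|^2+M^2\|w\|^2=(f,w)$. Hence
\[
(f,(-\Delta_U)^{-1}f)\ge2(f,\chi_1w)-\|\nabla(\chi_1w)\|^2\ge(f,w).
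\]
So the Dirichlet free field in $U$ can be written near $K$ as an independent sum $\theta^M+\xi$, where $\theta^M$ has covariance $4\pi(-\Delta+M^2)^{-1}$. The increments of $\xi$ have variance $O(|x-y|^2|\log|x-y||)$, so $\xi$ is a Gaussian element of $C^{1/2}$.

\emph{The input from \cite{BW}.} Let $\theta_\epsilon^M$ have covariance $4\pi\int_{\epsilon^2}^\infty dt\,e^{t(\Delta-M^2)}$, and set
\[
V_\epsilon(\zeta)=\tfrac12b_\epsilon\int dx\,\big(\zeta_+e^{i\theta_\epsilon^M}+\zeta_-e^{-i\theta_\epsilon^M}\big).
\]
Here $b_\epsilon$ is the multiple of $\epsilon^{-1}$ for which the limiting correlation of two opposite charges is asymptotic to $(2\pi|x-y|)^{-2}$ at short distance. Let $A_\epsilon(\zeta)$ be half the second cumulant of $V_\epsilon(\zeta)$. By \cite[Theorem 5.1, Proposition 5.3, Lemmas 5.8 and 5.9]{BW}, $e^{-A_\epsilon(\zeta)}\E e^{V_\epsilon(\zeta)}$ is uniformly bounded on bounded subsets of $L^\infty(K)$ and converges to an entire function $\mathcal Z(\zeta)$. Moreover, the Taylor kernels of $\mathcal Z$ are integrable and are the pointwise limits of the regularized ones.

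\emph{Proof of \eqref{e:z}.} The kernel of $A_\epsilon$ is bounded for equal charges. For opposite charges it is at most $C|x-y|^{-2}$, and its limit differs from $(2\pi|x-y|)^{-2}$ by a locally integrable function. For admissible $\zeta$, the function $|\zeta(x)-\zeta(y)|^2/|x-y|^2$ is locally integrable. Thus, for suitable $c_\epsilon$, dominated convergence shows that $A_\epsilon(\zeta)-c_\epsilon\int\zeta_+\zeta_-$ tends to a finite part $Q_M(\zeta)$, defined with the same subtraction as in \eqref{e:Q}.

Take $\Xi_\epsilon=\theta^M_\epsilon+\xi$ and condition on $\xi$. Expanding the exponential in \eqref{e:z} shows that the expectation can only increase if $(\sigma,k+\xi)$ is replaced by $(|\sigma|,0)$. This gives bounded convergence to
\begin{equation}\label{e:zdef}
z(\sigma,k)=\E\,(e^{Q_M}\mathcal Z)(\sigma e^{\pm i(k+\xi)}).
\end{equation}

\emph{Proof of \eqref{e:bos}.} By the Markov property, the free field on $\R^2$ equals $\theta_i^M+\eta$ on $K_i$, where $\eta=\xi_i+h$ and the $\theta_i^M$ are independent of each other and of $\eta$. Let $\zeta^i=\zeta_\pm e^{\pm i\eta}\1_{K_i}$. We must show that
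\begin{equation}\label{e:kernels}
\dett(1+S_0\zeta)=\E\Big[e^{\sum_iQ_M(\zeta^i)-Q(\zeta)}\prod_i\mathcal Z(\zeta^i)\Big].
\end{equation}
The kernel of the quadratic form in the exponent is bounded by $C(1+\|\eta\|_{C^{1/2}})|x-y|^{-3/2}$. So both sides are entire in $\zeta\in L^\infty$ with integrable Taylor kernels, and it suffices to compare kernels at distinct points.

Multiply both formal power series by $e^{Q}$, regarded as a series of kernels off the diagonals. On the right we get the charge correlations of the massless free field,
\[
(2\pi)^{-n}\1_{\sum_jq_j=0}\prod_{j<j'}|x_j-x_{j'}|^{2q_jq_{j'}},\qquad q_j=\pm1.
\]
On the left, the factor $e^Q$ restores the two-cycles in the Fredholm expansion. This gives $|\det(1/(2\pi(x-x')))|^2$, with $x$ running over the positive and $x'$ over the negative charges. The two expressions agree by Cauchy's determinant identity.
\end{proof}

By \eqref{e:zdef}, $z$ is even and continuous in $k\in C^{1/2}$. Also $\partial_tz(t\chi,k)|_{t=0}=\int dx\,\chi p\cos k$, for a continuous function $p>0$.

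\subsection{Correlation inequalities}

Call an even function $G\ge0$ on a real vector space a \emph{Ginibre function} if $G(a+b)G(a-b)$ is a positive semidefinite kernel in $(a,b)$. Examples are $e^{-q}$ for a nonnegative quadratic form $q$, and $e^{J\cos}$ for $J\ge0$. The class is closed under products, composition with linear maps, and pointwise limits.

\begin{lemma}\label{lem:gin}
Integrating some variables of a Ginibre function against a centred Gaussian, flat or Lebesgue measure gives a Ginibre function. The characteristic function of a measure with a Ginibre density is a Ginibre function. If $G$ is a Ginibre function with $G(0)=1$, then
\begin{equation}\label{e:rsd}
G(x+y)G(x-y)\ge G(x)^2G(y)^2,
\end{equation}
and consequently
\begin{equation}\label{e:add}
G(x+y)+G(x-y)\ge2G(x)G(y).
\end{equation}
\end{lemma}

\begin{proof}
If $Y,Y'$ are independent copies of a centred Gaussian, then $(Y+Y')/2$ and $(Y-Y')/2$ are independent with equal laws. Substituting them in the product of two integrals exhibits a positive semidefinite kernel. Flat and Lebesgue measures are limits of Gaussian ones. Inequality \eqref{e:rsd} is the Cauchy--Schwarz inequality for the kernel at the points $(x\pm y)/2$.
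\end{proof}

We record three consequences. If $G\le1$, then
\begin{equation}\label{e:tri}
G(x+y)\ge G(x)^2G(y)^2.
\end{equation}
For a measure with a Ginibre density and a linear functional $\ell$, iterating $G(2\ell)\ge G(\ell)^4$ gives
\begin{equation}\label{e:gauss}
\avg{\cos\ell}\ge e^{-\avg{\ell^2}/2}.
\end{equation}
Finally, by \eqref{e:add}, multiplying such a density by a positive definite function increases every $\avg{\cos\ell}$, and hence decreases every $\avg{\ell^2}$. The same holds for conditioning on a closed subgroup, since this is the limit of multiplying by the heat kernel of the quotient.

Next we include $\sigma$. Consider finitely many real spins $\sigma_i$ with even compactly supported laws, and a centred Gaussian field $\theta$, possibly with flat modes. Let $\mathcal C$ be the closed convex cone generated by products of the $\sigma_i$ and of functions $\cos\ell(\theta)$. Let $\avg\cdot$ be the expectation with weight $e^H$, where $H\in\mathcal C$. Let $\avg\cdot^k$ be the same expectation when the Gaussian field has mean $k$.

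\begin{lemma}\label{lem:ferro}
The integral of $e^H$ over the spins is a positive definite Ginibre function of $\theta$. For $F,G\in\mathcal C$,
\begin{equation}\label{e:griffiths}
\avg{FG}\ge\avg F\avg G\ge0,\qquad \avg F^k\le\avg F.
\end{equation}
If $F\in\mathcal C$ depends only on the spins, then
\begin{equation}\label{e:transfer}
\avg F\avg{|F|}\ge\avg{F\cos\ell}^2\avg{\cos\ell}^2.
\end{equation}
\end{lemma}

\begin{proof}
Positive definiteness and $\avg F\ge0$ follow by expanding $e^H$. For the rest, take two copies and write $\theta=A-B$, $\theta'=A+B$. Then $A$ and $B$ are independent with equal laws, also when $\theta'$ has mean $k$. For $F\in\mathcal C$, both $F+F'$ and $F-F'$ are positive combinations of products of
\[
\sigma_i+\sigma_i',\qquad\sigma_i-\sigma_i',\qquad\cos\ell(A)\cos\ell(B),\qquad\sin\ell(A)\sin\ell(B).
\]
So is $e^{H+H'}$. A product of the spin factors has a nonnegative integral, by symmetry. Hence any such expression becomes a positive semidefinite kernel in $(A,B)$ after the spin integration. This proves the Ginibre property and \eqref{e:griffiths}. For \eqref{e:transfer}, apply the Cauchy--Schwarz inequality for the kernel obtained from $(F+F')e^{H+H'}$ to the functions $1$ and $e^{2i\ell}$.
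\end{proof}

\subsection{Lattice approximation}

Let $a=2^{-n}\le1/8$, and let $\Lambda$ be a bounded set. Let $\sigma$ be constant on the cells of the grid $a\Z^2$ and vanish on cells not contained in $\Lambda$. For $r>0$, define probability measures
\[
\mu_{\Lambda,a}(d\sigma)\propto\exp\Big[-\frac1{2\lambda^2}\sum_{i\sim j}(\sigma_i-\sigma_j)^2-r\|\sigma\|^2\Big]\prod_id\sigma_i,
\qquad\nu_{\Lambda,a}\propto D(\sigma)^N\mu_{\Lambda,a},
\]
and put
\[
Z_\Lambda(k)=\int\mu_{\Lambda,a}(d\sigma)\,D(\sigma,k)D(\sigma)^{N-1}.
\]
The fermions are not discretized.

By Proposition~\ref{prop:bos}, $\nu_{\Lambda,a}$ is the marginal of a joint law of $\sigma$ and $N$ fields $\theta=(\theta_1,\dots,\theta_N)$, observed outside the discs $U_i$. If we impose $|\sigma_i|\le R$, this law is a limit of systems covered by Lemma~\ref{lem:ferro}. Indeed, the counterterm $c_\epsilon\|\sigma\|^2$ only changes the even single spin laws. Whenever we use correlation inequalities, we tacitly impose this restriction with $R$ large. We then let $R\to\infty$ at fixed $a$, which is justified by \eqref{e:L2} below.

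\begin{corollary}\label{cor:mono}
\begin{enumerate}
\item[(i)] The moments of $\sigma$ are nonnegative and increase with $\Lambda$. The ratio $Z_\Lambda(k)/Z_\Lambda(0)$ decreases with $\Lambda$ and is at most $1$.
\item[(ii)] Replace the free field $\theta$ by $\theta+\eta$, with $\eta$ independent and centred Gaussian or flat. Then expectations of elements of $\mathcal C$ decrease, $Z_\Lambda(0)$ decreases, and $Z_\Lambda(k)/Z_\Lambda(0)$ increases.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), multiply the spins outside the smaller set by $t\in[0,1]$ in all interaction terms, keep the single spin laws fixed, and differentiate in $t$ using \eqref{e:griffiths}. The same argument applies to a shift of all $N$ fields. For (ii), condition on $\eta$. The first two claims follow from \eqref{e:griffiths} and from (i). The third follows by averaging \eqref{e:add} over $\eta$, because the partition function is a Ginibre function of the shift.
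\end{proof}

\section{Ultraviolet and infrared estimates; proof of the main theorems}\label{sec:main}

By \eqref{e:Q}, the rescaling $\sigma\mapsto s\sigma(s\,\cdot)$ changes the parameters according to
\[
(\lambda,r)\mapsto\Big(s\lambda,\;r+\frac N{2\pi}\log s^{-1}\Big).
\]
Given any $\lambda_0,r_0>0$, we may therefore assume without loss of generality that
\begin{equation}\label{e:units}
\lambda\le\lambda_0,\qquad r\ge r_0,\qquad r\lambda^2\le1.
\end{equation}

\subsection{The ultraviolet estimate}

In the unit square $T=[0,1]^2$, let $K=[\frac38,\frac58]^2$ and let $U$ be the concentric disc of radius $\frac14$. Fix a second disc $U'$, compactly contained in the interior of $T\setminus\bar U$, and a closed disc $K'\subset U'$. Let $\avg\cdot_T$ be the joint law of $(\sigma,\theta)$ for $\Lambda=K$, with the free field of $\R^2$ replaced by the Neumann free field of $T$. Write $h_l$ for the harmonic extension of $\theta_l$ into $U\cup U'$.

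\begin{theorem}\label{thm:uv}
There are $\lambda_0,r_0>0$ such that the following hold under \eqref{e:units}.
\begin{enumerate}
\item[(i)] For every disc $\Lambda$, the measure $\nu_\Lambda$ is well defined. As $a\to0$, $\nu_{\Lambda,a}\to\nu_\Lambda$ weakly on $C^{-\delta}$ and in the sense of moments.
\item[(ii)] For bounded $f$ with compact support, $\sup_{\Lambda,a}\avg{e^{\sigma(f)}}_{\Lambda,a}<\infty$.
\item[(iii)] There is $c>0$ such that for every $a$ there is $x\in K'$ with
\[
\avg{\sigma(\1_K)\cos h_1(x)}_T\ge c,\qquad\avg{\cos(h_1(x)-h_2(x))}_T\ge c.
\]
\end{enumerate}
\end{theorem}

\subsection{The infrared estimate}

Let $\1=(1,1,1,1)$. A \emph{tile} is a probability measure on $\R^4/2\pi\Z\1$ whose coordinates $t=(t_E,t_W,t_N,t_S)$ are attached to the sides of a square. We require its density $\omega$ to be a continuous Ginibre function that is invariant under the symmetries of the square and is bounded by $Ce^{-c\operatorname{dist}(t,\R\1)^2}$. Its \emph{activity} and its two \emph{variances} are
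\[
\alpha=\avg{\cos t_E},\qquad v=\avg{(t_E-t_W)^2},\qquad u=\avg{(t_E+t_W-t_N-t_S)^2}.
\]

To define the \emph{blocked} tile $\mathcal R_B\omega$, arrange $B^2$ independent copies in a $B\times B$ square. Condition the two variables on each internal side to agree, with the configuration taken modulo a global shift in $2\pi\Z$. Then take the law of the averages along the four outer sides. By Lemma~\ref{lem:gin}, this is again a tile.

\begin{theorem}\label{thm:ir}
For all $\alpha_0,\eta>0$ there are integers $B_1,\dots,B_n$ with the following property. For every tile $\omega$ with $\alpha\ge\alpha_0$ and $v,u\le8\pi$, the tile $\mathcal R_{B_n}\cdots\mathcal R_{B_1}\omega$ satisfies
\begin{equation}\label{e:strong}
\mathbb P\big(t\notin2\pi\Z\1+[-\tfrac1{10},\tfrac1{10}]^4\big)\le\eta.
\end{equation}
\end{theorem}

Let $\phi=\theta_1-\theta_2$, and let $\omega_0$ be the law of its four side averages under $\avg\cdot_T$. Its density is a Gaussian density times the conditional expectation of the weight
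\[
W(\theta)=\int\mu_{K,a}(d\sigma)\prod_{l=1}^Nz(\sigma,h_l).
\]
By Lemmas~\ref{lem:gin} and~\ref{lem:ferro}, $\omega_0$ is a tile.

Without the weight, $\phi$ has covariance $8\pi(-\Delta)^{-1}$. The two linear combinations above are the pairings of $\nabla\phi$ with $(1,0)$ and with $(2x_1-1,1-2x_2)$, so $v=8\pi$ and $u=16\pi/3$. Since $W$ is positive definite, $\omega_0$ has $v,u\le8\pi$.

The functional $t_E-(h_1(x)-h_2(x))$ has bounded variance. So Theorem~\ref{thm:uv}(iii), \eqref{e:tri} and \eqref{e:gauss} give $\alpha\ge\alpha_0>0$, uniformly in $a$.

We fix $\eta$ as in Lemma~\ref{lem:peierls} below and set $\omega_*=\mathcal R_{B_n}\cdots\mathcal R_{B_1}\omega_0$ and $L=B_1\cdots B_n$. The length $L$ does not depend on $a$.

\subsection{Comparison with a network of blocks}

Call the squares of the grid $L\Z^2$ \emph{blocks}, and let $\Omega$ be a connected union of blocks. Let $\Lambda_\Omega$ be the union of the translates $K_T$ of $K$ in the unit squares $T\subset\Omega$.

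Let $\mathcal H\subset\bigoplus_{T\subset\Omega}H^1(T;\R^N)$ be defined by the following constraints on $\phi$. For $0\le i<n$, two adjacent squares of side $B_1\cdots B_i$ in the same square of side $B_1\cdots B_{i+1}$ have the same average on their common side. The same is required of adjacent blocks.

Restricting a function on $\R^2$ gives an element of $\mathcal H$ with no larger energy. So the free field $\theta'$ of $\mathcal H$ is the free field of $\R^2$ plus independent Gaussian and flat noise. Corollary~\ref{cor:mono}(ii) thus applies to the model on $\Lambda_\Omega$. When $\theta'$ is weighted by $\prod_TW$, the side averages $t^b$ of the blocks $b$ have density $\prod_b\omega_*(t^b)$ on the set where $t^b_e=t^{b'}_e$ for all internal sides $e=bb'$. We call this measure the \emph{network}. Let $Y(s)$ be the integral of the same density over the set $\{t^b_e-t^{b'}_e=s_e\}$.

\begin{lemma}\label{lem:peierls}
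There is a universal $\eta>0$ such that \eqref{e:strong} for $\omega_*$ implies the following.
\begin{enumerate}
\item[(i)] Let $\Omega$ be a square, and let $b,b'$ be blocks whose distance from $\partial\Omega$ is at least twice their mutual distance. Then $\avg{\cos\frac12(t_E^b-t_E^{b'})}\ge\frac12$ in the network.
\item[(ii)] Let $\Omega$ be a square with two holes of $3\times3$ blocks, at least $d\ge1$ blocks away from each other and from the outer boundary. Let $s$ be a jump of $4\pi$ across a path of block sides joining the holes. Then $Y(s)/Y(0)\le e^{-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard the $t^b$ as independent elements of $\R^4/8\pi\Z\1$, and replace the constraints by the weight
\[
\prod_e\exp\big[J\cos\tfrac14(t^b_e-t^{b'}_e-s_e)\big].
\]
For $s=0$, the network is obtained from this system by conditioning on a subgroup, so the expectation in (i) decreases. The new partition function is the convolution of the Ginibre function $Y$ with an even positive weight, so the ratio in (ii) increases by \eqref{e:add}. It thus suffices to treat the new system.

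Write $t^b=2\pi n_b\1+\rho^b$, with $n_b\in\Z/4\Z$ and $\rho^b_E\in[-\pi,\pi)$. Without the weight, $n_b$ is uniform and independent of $\rho^b$. Call $b$ \emph{bad} if $|\rho^b|_\infty>\frac1{10}$. With the weight, $b$ is bad with probability at most $\eta e^{8J}$, conditionally on all other blocks. Take $\eta=e^{-20J}$.

Call $e$ a \emph{defect} if its label $n_b-n_{b'}-s_e/2\pi$ is nonzero modulo $4$. Two sides are adjacent if they meet at an interior vertex or touch the same hole. In case (i), let $\Gamma$ be a connected component of defects. In case (ii), let $\Gamma$ be the union of the components touching the holes. The labels outside $\Gamma$ sum to zero around every interior vertex and every hole. By planarity, they are the labels of a configuration $n'$ with $s=0$. Keeping one $n_b$ fixed makes the map $n\mapsto n'$ injective once the labelled set $\Gamma$ is given.

The ratio of the old weight to the new one is at most $e^{-0.9J}$ for each side of $\Gamma$ between good blocks, and at most $e^{2J}$ for each other side of $\Gamma$. The configurations with a given labelled $\Gamma$ therefore have total weight, relative to the partition function at $s=0$, at most
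\[
e^{-0.9J|\Gamma|}\Big\langle\prod_{b\text{ adjacent to }\Gamma}(1+e^{12J}\1_{b\text{ bad}})\Big\rangle\le(4e^{-0.9J})^{|\Gamma|}.
\]

In case (ii), the labels sum to $2$ around each hole. So $\Gamma$ joins the holes to each other or to the outer boundary, and $|\Gamma|\ge d$. In case (i), $n_b\ne n_{b'}$ requires a component that separates $b$ from $b'$. Such a component lies within $C|\Gamma|$ blocks of $b$ or of $b'$. In both cases there are at most $C^j$ labelled sets of size $j$. Both claims follow by taking $J$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ssb}}

By Theorem~\ref{thm:uv}(i)--(ii) and Corollary~\ref{cor:mono}(i), the moments of $\nu_\Lambda$ are nonnegative on nonnegative test functions, increase with the disc $\Lambda$, and satisfy a uniform exponential bound. They therefore converge to the moments of a unique even measure $\nu$. The family \eqref{e:nu} is Euclidean covariant, and by monotonicity the limit does not depend on the exhausting discs. So $\nu$ is Euclidean invariant.

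To prove \eqref{e:lro}, take unit squares $T\ne T'$ in blocks $b,b'$, and let $\Omega$ be a large square. We work in the joint law on $\Lambda_\Omega$. Let $x_T,x_{T'}$ be the translates of the point in Theorem~\ref{thm:uv}(iii), and put
\[
F=\sigma(\1_{K_T})\sigma(\1_{K_{T'}}),\qquad\ell=h_1(x_T)-h_1(x_{T'}).
\]
Let $\ell_\pm$ be the difference of the averages of $\frac12(\theta_1\pm\theta_2)$ over the east sides of $b$ and $b'$. Lemma~\ref{lem:peierls}(i) and Corollary~\ref{cor:mono}(ii) give $\avg{\cos\ell_-}\ge\frac12$. The symmetry $\theta_2\mapsto-\theta_2$ gives the same bound for $\ell_+$. The variance of $\ell-\ell_+-\ell_-$ is bounded by a constant depending only on $L$. Thus \eqref{e:tri} and \eqref{e:gauss} give $\avg{\cos\ell}\ge c$.

Comparing with independent Neumann fields in all unit squares, again by Corollary~\ref{cor:mono}(ii), we get
\[
\avg{F\cos\ell}\ge\avg{\sigma(\1_K)\cos h_1(x)}_T^2\ge c.
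\]
Also $\avg{|F|}\le C$ by Theorem~\ref{thm:uv}(ii). Inequality \eqref{e:transfer} now yields $\avg F\ge c$, with $c>0$ independent of $a$, $T$ and $T'$. By Corollary~\ref{cor:mono}(i), the bound persists for every $\Lambda\supset\Omega$. This gives \eqref{e:lro} for any $f\ge0$ with $f\ge1$ on a square of side $3$. \qed

\subsection{Proof of Theorem~\ref{thm:mass}}

By Lemma~\ref{lem:vortex}, the kernel of \eqref{e:meson} under $\nu_{\Lambda,a}$ is nonnegative and at most
\[
\frac1{2\pi^2|x-y|^2}\,\frac{Z_\Lambda(2\vartheta)}{Z_\Lambda(0)}.
\]
The ratio is at most $1$, so we may assume that $|x-y|\ge100L$. Let $\Omega$ be a square of blocks around $x$ with side about $10|x-y|$, from which the $3\times3$ blocks around $x$ and around $y$ are removed. Choose a branch of $\vartheta$ on $\Omega$ with a cut along block sides, and let $k=(2\vartheta,0,\dots,0)$. Its energy away from the cut satisfies $\|k\|^2_{\mathcal E}\le C\log|x-y|$. For $\Lambda\supset\Omega$, Corollary~\ref{cor:mono} gives
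\[
\frac{Z_\Lambda(2\vartheta)}{Z_\Lambda(0)}\le G(k),\qquad G(k):=\frac{\E\prod_TW(\theta'+k)}{\E\prod_TW(\theta')}.
\]
Here $G$ is a Ginibre function bounded by $1$. If $k'\in\mathcal H$, then the Cameron--Martin formula and the evenness of $W$ give $G(k')\ge e^{-\|k'\|_{\mathcal E}^2/2}$.

The function $k$ satisfies the constraints inside the blocks, and between blocks it has the jumps $s$ of Lemma~\ref{lem:peierls}(ii). Write $k=k_s+k'$, with $k'\in\mathcal H$ and $k_s$ orthogonal to $\mathcal H$. Integrating over the affine space $k_s+\mathcal H$ and using \eqref{e:tri},
\[
\frac{Y(s)}{Y(0)}=e^{-\|k_s\|_{\mathcal E}^2/2}G(k_s)\ge e^{-\|k_s\|_{\mathcal E}^2/2}G(k)^2G(k')^2\ge e^{-\|k\|_{\mathcal E}^2}G(k)^2.
\]
Lemma~\ref{lem:peierls}(ii) therefore gives $G(k)\le|x-y|^Ce^{-c|x-y|/L}$. This proves the theorem for $\nu_{\Lambda,a}$, uniformly in $a$.

The function $-\Tr(S_\sigma fS_\sigma f')$ is nonnegative $\nu_{\Lambda,a}$-almost surely and is continuous $\nu_\Lambda$-almost everywhere. Theorem~\ref{thm:uv}(i) and Fatou's lemma complete the proof. \qed

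\section{The ultraviolet estimate}\label{sec:uv}

We compare the model with one in which the fermions have mass $1$ outside a square. Throughout this section, $\Lambda'\supset\Lambda$ is a square with integer corners, $S=(\Dirac+1)^{-1}$, and $\E_\mu$ is the expectation for $\mu=\mu_{\Lambda,a}$. No constant depends on $a$.

\subsection{A bound on the massive determinant}

\begin{lemma}\label{lem:det}
There are $\eta_0,C>0$ with the following property. If $X,V$ are real, bounded and supported in $\Lambda'$, and $\|X\|_{-\delta}\le\eta_0$, then
\[
|\log\dett(1+SX)|\le C|\Lambda'|,\qquad|\dett(1+S(X+V))|\le e^{C|\Lambda'|+C\|V\|^2}.
\]
\end{lemma}

\begin{proof}
Write $S=O\J$, where $O$ is a unitary Fourier multiplier. The operator $SX$ is similar to $O\J^{1/2}X\J^{1/2}$. By Lemma~\ref{lem:schatten}, the latter has norm at most $\frac12$ and $S_3$ norm at most $C|\Lambda'|^{1/3}$. This gives the first bound.

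Let $S^X=(1+SX)^{-1}S$. Lemma~\ref{lem:schatten} and the Neumann series give
\[
S^X-S=\J^{3/5}A_1\J^{3/5},\qquad S^X-S+SXS=\J^{3/5}A_2\J^{3/5},
\]
with $\|A_1\|_{S_\infty}\le C$ and $\|A_2\|_{S_2}\le C|\Lambda'|^{1/2}$. In Fourier space one sees that $\|\J^{3/5}V\J^{1/2}\|_{S_2}\le C\|V\|$. The product rule for $\dett$ reads
\begin{multline*}
\dett(1+S(X+V))=\dett(1+SX)\,\dett(1+S^XV)\\
\times\exp\Big(\Tr(S^X-S+SXS)V-\tfrac12\Tr\big[(S^XV)^2-(SV)^2\big]\Big).
\end{multline*}
By the preceding bounds, the exponent is at most $C|\Lambda'|^{1/2}\|V\|+C\|V\|^2$ in absolute value.

For the remaining factor we follow \cite{Seiler}. The inequality $|\det(1+A)|^2\le e^{\Tr(A+A^*+A^*A)}$ implies
\[
|\dett(1+A)|\le\exp\big(\tfrac14\|A+A^*\|_{S_2}^2\big).
\]
Take $A=\J^{-1/2}S^XV\J^{1/2}$. It differs from $A_0=O\J^{1/2}V\J^{1/2}$ by an operator of $S_2$ norm at most $C\|V\|$. With $[p]=(1+|p|^2)^{1/2}$, we have $|O(p)+O(p+q)^*|\le C\min(1,[q]/[p])$. Hence
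\[
\|A_0+A_0^*\|_{S_2}^2\le C\int dq\,|\hat V(q)|^2\int dp\,\frac{\min(1,[q]/[p])^2}{[p][p+q]}\le C\|V\|^2. \qedhere
\]
\end{proof}

\subsection{Gaussian estimates}

Expand in the Haar basis of $\R^2$, normalized in $L^\infty$. Let $c_I$ be the coefficients of level $n(I)\ge0$, where level $0$ includes the indicators of the unit squares. We use the standard bounds
\[
\|V\|_{-\delta}\le C\sup_I2^{-\delta n(I)}|c_I|,\qquad\|V\|_{H^\delta}^2\le C\sum_I4^{(\delta-1)n(I)}c_I^2.
\]
Let $\|\cdot\|_\mu$ be the Cameron--Martin norm of $\mu$. For $\lambda\le1\le r$, the discrete Poincar\'e inequality gives
\begin{equation}\label{e:poinc}
\sum_{n(I)=n}4^{-n}c_I^2\le C\min(r^{-1},4^{-n})\|V\|_\mu^2 .
\end{equation}
In particular, the $c_I$ have bounded variances under $\mu$.

\begin{lemma}\label{lem:gaussest}
Given $C_0$, there is $r_0$ such that the following hold for $\lambda\le1$ and $r\ge r_0$.
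\begin{enumerate}
\item[(a)] If a quadratic form satisfies $|q(V)|\le C_0\|V\|_{H^\delta}^2$, then $\E_\mu e^{q-\E_\mu q}\le e^{C|\Lambda'|}$.
\item[(b)] $\E_\mu|\dett(1+S(\sigma-\1_{\Lambda'}))|^{4N}\le e^{C|\Lambda'|}$.
\item[(c)] If $\Lambda=\Lambda'$, then $\mu(\|\sigma-\1_\Lambda\|_{-\delta}\le\eta_0)\ge e^{-C|\Lambda|}$.
\end{enumerate}
Only the constant in (c) depends on $\lambda$ and $r$.
\end{lemma}

\begin{proof}
(a) Relative to $\|\cdot\|_\mu$, the contribution of level $n$ to $\|V\|_{H^\delta}^2$ has rank at most $C4^n|\Lambda'|$. By \eqref{e:poinc}, its norm is at most $C4^{\delta n}\min(r^{-1},4^{-n})$. Summing over $n$ shows that $q$ has Hilbert--Schmidt norm at most $C|\Lambda'|^{1/2}$, and operator norm at most $\frac14$ when $r_0$ is large. The Gaussian integral is then bounded as claimed.

(b) Split $\sigma=\sigma^\flat+\sigma^\sharp$, where $\sigma^\flat$ keeps the coefficients with $|c_I|\le c\eta_02^{\delta n(I)}$. Then $\|\sigma^\flat\|_{-\delta}\le\eta_0$ for small $c$, and Gaussian tails give $\E_\mu\|\sigma^\sharp\|^2\le C|\Lambda'|$. We use the dual form of the Gaussian transport inequality \cite{BoG}:
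\[
\log\E_\mu e^{F}\le\E_\mu\sup_V\big[F(\sigma+V)-\tfrac12\|V\|_\mu^2\big].
\]
Take $F=4N\log|\dett(1+S(\sigma-\1_{\Lambda'}))|$. Lemma~\ref{lem:det} with $X=\sigma^\flat$ gives
\[
F(\sigma+V)\le C\big(|\Lambda'|+\|\sigma^\sharp\|^2+\|V\|^2\big).
\]
The last term is absorbed because $\frac12\|V\|_\mu^2\ge r\|V\|^2$.

(c) Choose a lattice function $V$ with values in $[0,1]$ that equals $1$ outside a boundary layer of small fixed width. This can be done with $\|V-\1_\Lambda\|_{-\delta}\le\eta_0/2$ and $\|V\|_\mu^2\le C|\Lambda|$. By \v Sid\'ak's inequality \cite{Sidak} for the Haar coefficients, the symmetric event $\{\|\sigma\|_{-\delta}\le\eta_0/2\}$ has probability at least $e^{-C|\Lambda|}$. Translating it by $V$ costs at most a factor $e^{-\|V\|_\mu^2/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uv}(i)--(ii)}

For a large disc $\Delta$ and a step function $\tau$ supported in $\Lambda'$, expanding $\log D$ around $\1_\Delta$ gives
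\[
D(\1_\Delta+\tau)/D(\1_\Delta)=e^{L_\Delta(\tau)+Q_\Delta(\tau)}\dett(1+S_{\1_\Delta}\tau).
\]
Here $L_\Delta$ and $Q_\Delta$ are the finite parts of $\Tr S_{\1_\Delta}\tau$ and $-\frac12\Tr(S_{\1_\Delta}\tau)^2$, with subtractions that do not depend on $\Delta$. By \cite[Theorem 6.1(v)]{BW}, $S_{\1_\Delta}\to S$ locally uniformly off the diagonal as $\Delta\uparrow\R^2$. The difference solves the massive Dirac equation, so it tends to $0$ smoothly on $\Lambda'\times\Lambda'$. Hence the ratio converges to
\[
D_+(\tau)=e^{\kappa\int\tau+Q_1(\tau)}\dett(1+S\tau),
\]
with $\kappa$ a constant. The form $Q_1$ is translation invariant, with $|Q_1(V)|\le C\|V\|_{H^\delta}^2$. The kernel of $Q_1-Q$ is $O(1+\log^2|x-y|)$ on bounded sets, so $|\E_\mu Q_1-\E_\mu Q|\le C(\Lambda')$. Moreover $D_+(-\1_{\Lambda'})>0$, because the compact operator $\1_{\Lambda'}S\1_{\Lambda'}$ has norm less than $1$.

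In the bosonic representation, the exterior mass $\1_{\Delta\setminus\Lambda'}$ adds an element of $\mathcal C$ to $H$. So \eqref{e:griffiths} gives
\begin{equation}\label{e:plus}
\E_\mu D(\sigma)^{2N}\le\frac{\E_\mu D_+(\sigma-\1_{\Lambda'})^{2N}}{D_+(-\1_{\Lambda'})^{2N}},\qquad
\avg F_{\Lambda,a}\le\frac{\E_\mu[F\,D_+(\sigma-\1_{\Lambda'})^N]}{\E_\mu D_+(\sigma-\1_{\Lambda'})^N}
\end{equation}
for functions $F\in\mathcal C$ of $\sigma$. Write
\[
D_+(\sigma-\1_{\Lambda'})=e^{\E_\mu Q_1(\sigma)+\Psi(\sigma)}\dett(1+S(\sigma-\1_{\Lambda'})).
\]
Then $\Psi$ is the sum of $Q_1-\E_\mu Q_1$, a linear term of variance $O(|\Lambda'|)$, and a constant of size $O(|\Lambda'|)$. By Lemma~\ref{lem:gaussest}(a), $\E_\mu e^{\pm4N\Psi}\le e^{C|\Lambda'|}$. Together with part (b), this gives
\begin{equation}\label{e:upper}
\E_\mu\big[e^{-\E_\mu Q_1}D_+(\sigma-\1_{\Lambda'})\big]^{2N}\le e^{C|\Lambda'|}.
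\end{equation}
By \eqref{e:plus}, uniformly in $a$, $\lambda\le1$ and $r\ge r_0$,
\begin{equation}\label{e:L2}
\E_\mu\big[e^{-\E_\mu Q}D(\sigma)\big]^{2N}\le C(\Lambda').
\end{equation}

\emph{Proof of (i).} Under $\mu$, the pair $(\sigma,Q-\E_\mu Q)$ converges in law on $C^{-\delta}\times\R$ to its continuum counterpart. Indeed, any finite set of Haar coefficients converges, and the high levels are uniformly negligible by \eqref{e:poinc} and the proof of Lemma~\ref{lem:gaussest}(a). The density $(e^{-\E_\mu Q}D)^N$ is a continuous function of this pair, and it is bounded in $L^2$ by \eqref{e:L2}. Its limit is nonnegative, and is positive when $\|\sigma\|_{-\delta}$ is small. This proves (i).

\emph{Proof of (ii).} Take $\Lambda=\Lambda'$. By Markov's inequality, for large $C$ the event $\{\Psi<-C|\Lambda|\}$ has less than half the probability of the event in Lemma~\ref{lem:gaussest}(c). The first bound of Lemma~\ref{lem:det} then shows that
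\[
\E_\mu\big[e^{-\E_\mu Q_1}D_+(\sigma-\1_\Lambda)\big]^N\ge e^{-C|\Lambda|}.
\]
Let $f\ge0$ be bounded and supported in a unit square, and let $f_x$ run over its integer translates in $\Lambda$. By \eqref{e:griffiths}, \eqref{e:plus}, \eqref{e:upper} and the Cauchy--Schwarz inequality,
\[
\prod_x\avg{\cosh\sigma(f_x)}_{\Lambda,a}\le\Big\langle\prod_x\cosh\sigma(f_x)\Big\rangle_{\Lambda,a}\le e^{C|\Lambda|}.
\]
Given $\Lambda_0$, take $\Lambda$ so large that at least half of the factors on the left are at least $\avg{\cosh\sigma(f)}_{\Lambda_0,a}$. This is possible by monotonicity. Thus $\avg{\cosh\sigma(f)}_{\Lambda_0,a}\le e^{2C}$. General $f$ follow from positivity of the moments and H\"older's inequality. \qed

\subsection{Proof of Theorem~\ref{thm:uv}(iii)}

The Neumann field of $T$ is the free field of $\R^2$ plus an independent Gaussian field $\eta$ that is harmonic inside $T$. So the law of $\sigma$ under $\avg\cdot_T$ is proportional to $D_T(\sigma)^N\mu_{K,a}$, where $D_T(\sigma)=\E D(\sigma,\eta)$.

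We first show that $e^{-Q}D_T$ extends to an entire function on the elements of $C^{-\delta}$ supported in $K\cup K'$, bounded on balls. The form $Q$ is a logarithmic Fourier multiplier. Its commutator with $g\in C^{1/2}$ maps $H^{-2\delta}$ to $H^{2\delta}$ locally, with norm at most $C\|g\|_{C^{1/2}}$. Also $\|e^{i\eta}\|_{C^{1/2}}\le C(1+\|\eta\|_{C^1})^{1/2}$. Hence
\[
|e^{-Q(\sigma)}D(\sigma,\eta)|\le\exp\Big[C\|\sigma\|_{-\delta}^2(1+\|\eta\|_{C^1})+C\|\sigma\|_{-\delta}^3(1+\|\eta\|_{C^1})^{3/2}\Big],
\]
and the right-hand side is integrable in $\eta$.

Fix a nonzero smooth $\chi\ge0$ supported in $K'$. For $\sigma$ supported in $K$, \eqref{e:bos} and the remark after its proof give
\[
\Phi(\sigma):=\partial_t\log D_T(\sigma+t\chi)\big|_{t=0}=\int dx\,\chi(x)p(x)\avg{\cos h_1(x)\mid\sigma}_T.
\]
Thus $\Phi$ is bounded. It is also analytic near $0$, so
\[
\Phi(\sigma)=\sigma(g)+O(\|\sigma\|_{-\delta}^2),\qquad g(y)=\int dx\,\chi(x)\frac{\E\cos(\eta(x)-\eta(y))}{2\pi^2|x-y|^2}>0.
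\]

Let $\lambda\to0$ under \eqref{e:units}. Under $\mu_{K,a}$, the quantity $\|\sigma\|_{-\delta}/\lambda$ has bounded moments and $Q-\E_\mu Q=O(\lambda^2)$ in $L^2$. So the density $(e^{-\E_\mu Q}D_T)^N$ tends to $1$ in probability, uniformly in $a$. It is bounded in $L^2$, by Corollary~\ref{cor:mono}(ii) for $2N$ flavours and \eqref{e:L2}. Therefore
\[
\avg{\sigma(\1_K)\Phi(\sigma)}_T=\E_\mu[\sigma(\1_K)\sigma(g)]+o(\lambda^2)\ge c\lambda^2
\]
for $\lambda\le\lambda_0$, where the last step uses $r\lambda^2\le1$. This gives a point $x\in K'$ that satisfies the first inequality in (iii).

Given $\sigma$, the flavours are independent, identically distributed and even. Hence
\[
\avg{\cos(h_1(x)-h_2(x))}_T=\big\langle\avg{\cos h_1(x)\mid\sigma}_T^2\big\rangle_T\ge\frac{\avg{\sigma(\1_K)\cos h_1(x)}_T^2}{\avg{\sigma(\1_K)^2}_T}\ge c. \qquad\qed
\]

\section{The infrared estimate}\label{sec:ir}

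We show that a positive activity lowers the variance $v$, and that once $v<8\pi$ a small activity grows.

\subsection{Flows}

Let $\omega$ be a tile with $v,u\le8\pi$. Its characters are the vectors $j\in\R^4$ with integer \emph{charge} $j\cdot\1$. Write $g(j)=\avg{\cos(j\cdot t)}$, and let $e_E,e_W,e_N,e_S$ be the unit vectors. A vector of charge zero has the form
\[
j=p_1(e_E-e_W)+p_2(e_N-e_S)+q(e_E+e_W-e_N-e_S).
\]
By symmetry and \eqref{e:gauss},
\begin{equation}\label{e:neutral}
\Var(j\cdot t)=v|p|^2+uq^2,\qquad g(j)\ge e^{-(v|p|^2+uq^2)/2}.
\end{equation}

Consider $B^2$ tiles $T$, with $B\ge8$. A \emph{flow} is a family $j=(j^T)$ of characters whose two entries on each internal side cancel. We regard the entries as outward fluxes and write $j\cdot t=\sum_Tj^T\cdot t^T$. After gluing, $j\cdot t$ depends only on the fluxes through the outer sides. A flow is \emph{null} if these fluxes vanish.

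Gluing is conditioning on a subgroup on which all null flows are trivial. We therefore have the following comparison principle. In the blocked measure, $\avg{\cos(j\cdot t)}$ is at least its value in the product measure weighted by $e^{J\cos(j'\cdot t)}$, for any null flow $j'$ and any $J\ge0$. Variances satisfy the reverse inequality.

Primes will denote the parameters of $\mathcal R_B\omega$. On $[-B/2,B/2]^2$, take the fluxes of the vector fields $(1/B,0)$ and $2(x_1,-x_2)/B^2$. The comparison principle with $J=0$ and \eqref{e:neutral} give
\begin{equation}\label{e:vu}
v'\le v,\qquad u'\le\tfrac23v+B^{-2}u.
\end{equation}
In particular, the bounds $v,u\le8\pi$ are preserved. Constants in this section are universal unless a dependence is indicated.

\subsection{Activity lowers the variance}

\begin{lemma}\label{lem:v}
$v'\le v-cB^{-4}\alpha^4v^4$.
\end{lemma}

\begin{proof}
We may assume $\alpha>0$. Let $d=e_E-e_W$ and $X=B^{-1}\sum_Td\cdot t^T$. Then $X$ has variance $v$ in the product measure and $v'$ after gluing. For a null flow $j$ with all $g(j^T)>0$, put $\ell_T(s)=\log g(j^T+sd)$. In the product measure, differentiating $\avg{\cos(j\cdot t+sX)}$ twice at $s=0$ gives
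\begin{equation}\label{e:gain}
\gamma(j):=-\mathrm{Cov}\big(X^2,\cos(j\cdot t)\big)=\frac1{B^2}\prod_Tg(j^T)\Big[\sum_T\big(\ell_T''(0)+v\big)+\Big(\sum_T\ell_T'(0)\Big)^2\Big].
\end{equation}
By \eqref{e:rsd}, $\ell_T''(0)\ge-v$, so every term is nonnegative. Let $\gamma=\sup_j\gamma(j)\le2v$, and let $\ell(s)=\log g(sd)$. We use three null flows.

First, send a current $s\in[0,1]$ around a ring of eight tiles. One of them has $j^T=sd$, and the product in \eqref{e:gain} is bounded below by \eqref{e:neutral}. Hence $\ell''(s)+v\le CB^2\gamma$.

Second, put $e_E$ on one tile and $-e_W$ on its east neighbour. The product is $\alpha^2$. Let $\xi$ be the value of $\sum_T\ell_T'(0)$ for this flow.

Third, separate these two tiles by a tile carrying $d$. The product is then at least $c\alpha^2$, and the sum becomes $\xi+\ell'(1)$.

By \eqref{e:gain}, both $|\xi|$ and $|\xi+\ell'(1)|$ are at most $CB\gamma^{1/2}/\alpha$. Since $\ell'(0)=0$,
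\[
v=\int_0^1ds\,(\ell''(s)+v)-\ell'(1)\le CB^2\gamma+CB\gamma^{1/2}/\alpha.
\]
Thus $\gamma\ge cB^{-2}\alpha^2v^2$.

Choose $j$ with $\gamma(j)\ge\gamma/2$, and weight the product measure by $e^{J\cos(j\cdot t)}$. For $J\in[0,1]$, the weighted value of $\avg{X^2}$ is at most $v-J\gamma/2+CJ^2$. By the comparison principle, it is at least $v'$. Optimizing over $J$ gives $v'\le v-c\gamma^2$.
\end{proof}

\subsection{Growth of the activity}

Let $I$ be the set of tiles whose centres lie in the central square of side $B/2$. For $i\in I$, we construct a flow $j_i$ with charge $1$ in tile $i$, no other charge, and outer flux spread uniformly over the east side.

Let $z_i$ be the centre of tile $i$ in $[0,B]^2$, and let $G_i$ solve $-\Delta G_i=\delta_{z_i}-B^{-2}$ with Neumann boundary conditions. Take the fluxes of
\[
F=-\nabla G_i+(x_1/B^2,0).
\]
By adding bounded circulations around the corners of tile $i$, we arrange that $j_i^i=e_E$. By reflection, $G_i$ is a sum of four torus Green's functions. So at distance $\rho$ from $z_i$ we have $|F|=(2\pi\rho)^{-1}+O(B^{-1})$ and $|\nabla F|=O(\rho^{-2})$. In the notation of \eqref{e:neutral}, summing over the tiles other than $i$ gives $\sum|p|^2\le\frac1{2\pi}\log B+C$ and $\sum q^2\le C$. Thus
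\begin{equation}\label{e:source}
\prod_Tg(j_i^T)\ge c\,\alpha B^{-v/4\pi}.
\end{equation}

Add an independent uniform angle $\tau$ to the product measure, and weight it by
\begin{equation}\label{e:star}
\prod_{i\in I}e^{\cos(j_i\cdot t-\tau)}.
\end{equation}
Condition on the gluing, and on $\tau$ being the average over the east side. The weight becomes constant and we recover the blocked measure. Hence $\alpha'\ge\avg{\cos\tau}$, where the expectation has weight \eqref{e:star}.

\begin{lemma}\label{lem:alpha}
We always have $\alpha'\ge cB^{-2}\alpha$. There is $\alpha_*(B)>0$ such that $\alpha\le\alpha_*(B)$ implies $\alpha'\ge c_0B^{2-v/4\pi}\alpha$, where $c_0>0$ is universal.
\end{lemma}

\begin{proof}
The first claim is \eqref{e:source} together with the comparison principle. For the second, let $\iota(n)>0$ be the Fourier coefficients of $e^{\cos}$, normalized by $\iota(0)=1$. For $n\in\Z^I$, set
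\[
P(n)=\prod_{i\in I}\iota(n_i)\prod_Tg\Big(\sum_in_ij_i^T\Big).
\]
Then $\avg{\cos\tau}=Z_1/Z_0$, where $Z_k$ is the sum of $P(n)$ over $\sum_in_i=k$. Each factor of $P$ satisfies \eqref{e:rsd}, so $P$ satisfies \eqref{e:add}.

Let $\mathcal A=\{k\in\Z:g(ke_E)>\alpha^{1/4}\}$. For $\alpha<1$, this set is symmetric and contains $0$. By \eqref{e:tri}, it contains no two consecutive integers. Let $\mathcal N$ be the set of $n\in\mathcal A^I$ with $\sum_in_i=0$, and let $\1_i$ be the unit vectors of $\Z^I$. The sets $\mathcal N+\1_i$ are then pairwise disjoint. By \eqref{e:add} and \eqref{e:source},
\[
Z_1\ge\sum_{i\in I}\sum_{n\in\mathcal N}P(n+\1_i)\ge P(\mathcal N)\sum_{i\in I}P(\1_i)\ge cB^{2-v/4\pi}\alpha\,P(\mathcal N).
\]

It remains to show that $Z_0\le2P(\mathcal N)$. Suppose $n_i\notin\mathcal A$. The restriction $j$ of $\sum_kn_kj_k$ to tile $i$ differs from $n_ie_E$ by a vector of charge zero. So \eqref{e:tri} and \eqref{e:neutral} give $g(j)\le C(n,B)\alpha^{1/8}$. Consequently
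\[
Z_0-P(\mathcal N)\le\sum_{n\in\Z^I}\min\big(1,C(n,B)\alpha^{1/8}\big)\prod_i\iota(n_i).
\]
By dominated convergence, this is at most $1$ when $\alpha\le\alpha_*(B)$. Since $P(\mathcal N)\ge P(0)=1$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ir}}

All choices below depend only on $\alpha_0$ and $\eta$.

Block once with $B_1=8$. By Lemmas~\ref{lem:v} and~\ref{lem:alpha}, the new tile has $v\le v_1<8\pi$ and $\alpha\ge\alpha_1>0$.

Next fix $B\ge8$ with $c_0B^{2-v_1/4\pi}\ge1$, and iterate $\mathcal R_B$. By Lemma~\ref{lem:alpha}, the activity does not decrease while it is at most $\alpha_*(B)$, and it never drops by more than a factor $cB^{-2}$. It therefore stays above
\[
\alpha_-=\min\big(\alpha_1,cB^{-2}\alpha_*(B)\big).
\]
Lemma~\ref{lem:v} now forces $v\to0$, and then \eqref{e:vu} forces $u\to0$. Both limits are uniform in the initial tile.

Finally, block with a large factor $B'$, and use \eqref{e:star}. For fixed $B'$, each $j_i\cdot t-t_E^i$ tends to $0$ in the product measure as $v,u\to0$, by \eqref{e:neutral}. Since the weight is bounded above and below,
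\[
\avg{\cos\tau}=\frac{\int d\tau\,\varphi(\tau)^{|I|}\cos\tau}{\int d\tau\,\varphi(\tau)^{|I|}}+o(1),\qquad\varphi(\tau)=\sum_{k\in\Z}\iota(k)g(ke_E)\cos k\tau.
\]
The function $\varphi$ is a constant multiple of $\avg{e^{\cos(t_E-\tau)}}$. So it is uniformly Lipschitz and lies between positive constants. Its Fourier coefficients are nonnegative, and hence
\[
\varphi(0)-\varphi(\tau)\ge2\iota(1)\alpha_-(1-\cos\tau).
\]
By Laplace's method, the ratio tends to $1$ as $B'\to\infty$, uniformly in the tile.

Choose first $B'$, and then the number of iterations of $\mathcal R_B$. This makes $1-\alpha$, $v$ and $u$ of the final tile as small as we wish, and \eqref{e:strong} follows from Markov's inequality. \qed

\begin{thebibliography}{99}

\bibitem{BG} T.~Ba{\l}aban and K.~Gaw\k{e}dzki. A low temperature expansion for the pseudoscalar Yukawa model of quantum fields in two space-time dimensions. \emph{Ann. Inst. H. Poincar\'e A}, 36, 1982.

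\bibitem{BR} G.A.~Battle and L.~Rosen. The FKG inequality for the Yukawa$_2$ quantum field theory. \emph{J. Stat. Phys.}, 22, 1980.

\bibitem{BW} R.~Bauerschmidt and C.~Webb. The Coleman correspondence at the free fermion point. \emph{J. Eur. Math. Soc.}, 26, 2024. Statement numbers refer to the arXiv version.

\bibitem{Bh} D.~Bhattacharya. The marginal sine-Gordon field theory. Preprint, arXiv:2611.29024.

\bibitem{BoG} S.G.~Bobkov and F.~G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.}, 163, 1999.

\bibitem{Coleman} S.~Coleman. Quantum sine-Gordon equation as the massive Thirring model. \emph{Phys. Rev. D}, 11, 1975.

\bibitem{CR} A.~Cooper and L.~Rosen. The weakly coupled Yukawa$_2$ field theory: cluster expansion and Wightman axioms. \emph{Trans. Amer. Math. Soc.}, 234, 1977.

\bibitem{FG} S.~Fabbri and L.~Goller. Chiral long-range order in three Euclidean lattice Gross--Neveu models. Preprint, arXiv:2606.13075.

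\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, and R.~S\'en\'eor. A renormalizable field theory: the massive Gross--Neveu model in two dimensions. \emph{Commun. Math. Phys.}, 103, 1986.

\bibitem{FH} E.~Fradkin and J.E.~Hirsch. Phase diagram of one-dimensional electron-phonon systems. I. The Su--Schrieffer--Heeger model. \emph{Phys. Rev. B}, 27, 1983.

\bibitem{FP} J.~Fr\"ohlich and Y.M.~Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. \emph{Commun. Math. Phys.}, 59, 1978.

\bibitem{GK} K.~Gaw\k{e}dzki and A.~Kupiainen. Gross--Neveu model through convergent perturbation expansions. \emph{Commun. Math. Phys.}, 102, 1985.

\bibitem{Ginibre} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Commun. Math. Phys.}, 16, 1970.

\bibitem{GN} D.J.~Gross and A.~Neveu. Dynamical symmetry breaking in asymptotically free field theories. \emph{Phys. Rev. D}, 10, 1974.

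\bibitem{KMR} C.~Kopper, J.~Magnen, and V.~Rivasseau. Mass generation in the large $N$ Gross--Neveu model. \emph{Commun. Math. Phys.}, 169, 1995.

\bibitem{Kosterlitz} J.M.~Kosterlitz. The critical properties of the two-dimensional XY model. \emph{J. Phys. C}, 7, 1974.

\bibitem{Lammers} P.~Lammers. A dichotomy theory for the height functions of the BKT transition. Preprint, arXiv:2211.14365.

\bibitem{MS} J.~Magnen and R.~S\'en\'eor. The Wightman axioms for the weakly coupled Yukawa model in two dimensions. \emph{Commun. Math. Phys.}, 51, 1976.

\bibitem{MMP} A.~Messager, S.~Miracle-Sol\'e, and C.~Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Commun. Math. Phys.}, 58, 1978.

\bibitem{RT} R.~Rannacher and S.~Turek. Simple nonconforming quadrilateral Stokes element. \emph{Numer. Methods Partial Differential Equations}, 8, 1992.

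\bibitem{RSD} O.~Regev and N.~Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.}, 31, 2017.

\bibitem{Seiler} E.~Seiler. Schwinger functions for the Yukawa model in two dimensions with space-time cutoff. \emph{Commun. Math. Phys.}, 42, 1975.

\bibitem{SS} E.~Seiler and B.~Simon. Bounds in the Yukawa$_2$ quantum field theory: upper bound on the pressure, Hamiltonian bound and linear lower bound. \emph{Commun. Math. Phys.}, 45, 1975.

\bibitem{Sidak} Z.~\v Sid\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.}, 62, 1967.

\bibitem{Simon} B.~Simon. \emph{Trace ideals and their applications}. American Mathematical Society, second edition, 2005.

\bibitem{Witten} E.~Witten. Some properties of the $(\bar\psi\psi)^2$ model in two dimensions. \emph{Nuclear Phys. B}, 142, 1978.

\end{thebibliography}
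\end{document}
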